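\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Steiner systems in $k$-out hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $q>r\ge 1$, and let every $r$-subset of an $n$-set choose $k$ random $q$-sets containing it. We show that, subject to the usual divisibility conditions, $k=O(\log\log n)$ choices suffice for the chosen sets to include an $(n,q,r)$-Steiner system with high probability. When $q$-sets are sampled independently, order $\log n$ of them per $r$-set are needed merely to cover the $r$-sets. In particular our result implies that the threshold for Steiner systems is $n^{r-q}\log n$, as conjectured by Kang, Kelly, K\"uhn, Methuku and Osthus. The proof rests on a coupling that lets most uncovered $r$-sets be covered by their own choices, and on an absorber obtained from an entropy comparison.
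\end{abstract}

\section{Introduction}

Many existence problems ask whether some hypergraph has a \emph{perfect matching}, that is, a set of edges covering each vertex exactly once. When the answer is yes, one would like to know how few of the edges, taken at random, will still do. If edges are kept independently, the average degree has to be logarithmic in order to avoid isolated vertices. For the complete uniform hypergraph (``Shamir's Problem'') logarithmic degree is also enough \cite{JKV}, and in fact isolated vertices are the last obstruction \cite{Kahn}. Expected numbers of perfect matchings suggest that much smaller degrees should work once this obstruction is removed, and the following model removes it.

\begin{quote}
\textbf{The $k$-out model.} Each vertex of a host hypergraph $\HH$ independently selects a uniformly random set of $k$ edges containing it. The selected edges form $\HH(k\text{-out})$.
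\end{quote}

For complete bipartite and complete graphs, $k=2$ gives a perfect matching w.h.p.\footnote{With high probability, meaning with probability tending to $1$ as $n\to\infty$.} \cite{Walkup,Frieze}. Devlin and Kahn \cite{DK} introduced the model for hypergraphs. They showed that for complete and complete partite hosts a constant $k$ gives a perfect \emph{fractional} matching, and suggested that it should give a perfect matching.

Here we find perfect matchings for the hosts of design theory. An \emph{$(n,q,r)$-Steiner system} is a family of $q$-subsets of $[n]$ containing each $r$-subset exactly once. So it is a perfect matching of the hypergraph $\HH_{n,q,r}$ whose vertices are the $r$-sets and whose edges are the sets $\binom Qr$ with $|Q|=q$. For $r=1$ this host is the complete $q$-uniform hypergraph. Call $n$ \emph{admissible} if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for all $i<r$. Keevash \cite{K14} proved that Steiner systems exist for all large admissible $n$; see also \cite{GKLO,DP}.

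\begin{theorem}\label{main}
For all $q>r\ge1$ there is a $C$ such that, if $k=\lceil C\log\log n\rceil$ and $n\to\infty$ through admissible values, then w.h.p.\ $\HH_{n,q,r}(k\text{-out})$ has a perfect matching.
\end{theorem}

\begin{corollary}\label{cor}
For all $q>r\ge 1$ there is a $C$ such that, for admissible $n$, the binomial random $q$-uniform hypergraph on $[n]$ with density $Cn^{r-q}\log n$ w.h.p.\ contains an $(n,q,r)$-Steiner system.
\end{corollary}

Earlier work concerns the setting of Corollary~\ref{cor}, which was conjectured by Simkin \cite{Simkin} for $q=r+1$ and by Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO} in general. Apart from $r=1$, it was known for Steiner triple systems, by work of Jain and Pham \cite{JP} and Keevash \cite{K22} following \cite{SSS,KKKMO}. For $r=2$, Delcourt, Kelly and Postle \cite{DKP} showed that density $n^{-(q-6)/2}$ suffices; see \cite{Postle} for a survey. Theorem~\ref{main} uses exponentially fewer $q$-sets per $r$-set than is possible in the binomial model. We expect that it holds with $k$ constant, but we do not prove this.

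\medskip

From now on an \emph{edge} is an $r$-subset of $[n]$, a \emph{face} is an $(r-1)$-subset, and a \emph{block} is a $q$-subset. A \emph{graph} is a subset of $\KK=\binom{[n]}r$. We write $d_G(f)$ for the number of edges of $G$ containing the face $f$, and $\Delta(G)=\max_f d_G(f)$. A \emph{packing} of $G$ is a set $M$ of edge-disjoint blocks whose edge set $\partial M$ lies in $G$. Its \emph{leave} is $G\sm\partial M$, and it is a \emph{decomposition} if the leave is empty. A \emph{$p$-random} set contains each possible element independently with probability $p$. Set
\[
h=\tbinom qr,\qquad N=\tbinom nr,\qquad D=\tbinom{n-r}{q-r}.
\]
The proof of Theorem~\ref{main} has two main parts. (Remaining definitions are in Section~\ref{prelim}.)

\begin{proposition}\label{approx}
For each sufficiently small $a>0$ there are $k=O(\log\log n)$ and $\alpha\in[n^{-2a},n^{-a}]$ with the following property. For each graph $G$ with $\Delta(\KK\sm G)\le\alpha^{1/3}n$, w.h.p.\ (uniformly in $G$) the first $k$ choices contain a packing of $G$ whose leave $E$ has $\Delta(E)\le\alpha n$.
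\end{proposition}

\begin{proposition}\label{absorb}
For each sufficiently small $c>0$ there are $\rho\in[n^{-c},n^{-c/2}]$ and $p^*\le n^{-c/2}/(\rho^hD)$ with the following property. Let $P^*$ and $W^*$ be independent sets of blocks, respectively $(\rho/D)$-random and $p^*$-random, and let $T$ consist of the blocks of $P^*$ that share no edge with another block of $P^*$. Then w.h.p., for every divisible $L\sub\KK\sm\partial T$ with $\Delta(L)\le n^{1-2c}$, the graph $L\cup\partial T$ has a decomposition contained in $T\cup W^*$.
\end{proposition}

The set $W^*$ is far too dense to lie in our $k$-out hypergraph. But a block of $W^*$ is used only if all its edges lie in $L\cup\partial T$, and this makes the resulting decomposition well spread. A limitation of the bounded absorbers of \cite{DKP}, explained there, is that they lose about a factor of two in the exponent. The exchanges behind Proposition~\ref{absorb} instead involve polynomially many blocks.

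\head{Outline.} Section~\ref{prelim} collects definitions and tools. Section~\ref{couplings} proves two coupling lemmas; the second is where we use the fact that \emph{every} edge makes a choice. Propositions~\ref{approx} and~\ref{absorb} are proved in Sections~\ref{secapprox} and~\ref{secabsorb}, and Theorem~\ref{main} in Section~\ref{secmain}.

\section{Preliminaries}\label{prelim}

We fix $q$ and $r$, take $n$ large, and ignore rounding. Logarithms are natural, $x\lesssim y$ means $x\le y\log^{O(1)}n$ with the exponent depending only on $q$, and \emph{w.o.p.}\ means with probability $1-n^{-\omega(1)}$.

We identify sets with indicator vectors, extend $\partial$ linearly to integer combinations of blocks, and write $\|\cdot\|$ for the $\ell_1$ norm. A graph is \emph{divisible} if for each $i<r$ the number of its edges containing any $i$-set is a multiple of $\binom{q-i}{r-i}$. Removing a packing preserves divisibility. A random set $Y$ is \emph{$\sigma$-spread} if $\pr(S\sub Y)\le\sigma^{|S|}$ for all $S$. We quote two results.

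\begin{thm}[\cite{FKNP}]\label{FKNP}
If a random packing $M$ is $\sigma$-spread, then w.h.p.\ a $(\sigma\log^3n)$-random set of blocks contains some possible value of $M$.
\end{thm}

\begin{thm}[\cite{DP}, a consequence of the Refined Omni-Absorber Theorem]\label{DP}
There is a $C$ such that for each divisible $L$ with $\Delta(L)\le n/C$ there is a graph $A$, disjoint from $L$, such that $A$ and $A\cup L$ both have decompositions and $\Delta(A)\le C\max\{\Delta(L),n^{1-1/r}\log n\}$.
\end{thm}

\head{Choices.} Give each edge an infinite sequence of independent uniform blocks containing it, its \emph{choices}. The first $k$ choices of all the edges can be coupled to lie in $\HH_{n,q,r}(k\text{-out})$, so we work with these. If each edge uses an independent $\mathrm{Poi}(\mu)$ number of its choices, the result is a $(1-e^{-h\mu/D})$-random set of blocks. Taking $\mu$ to be a large multiple of $\log n$ shows that Corollary~\ref{cor} follows from our proof of Theorem~\ref{main}. In the other direction, for $\mu\le\log n$ a Chernoff bound gives the following.
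\begin{equation}\label{overflow}
\parbox{0.86\textwidth}{\emph{The first $k$ choices can be coupled to contain a $(\mu/D)$-random set, except for some lost blocks. W.o.p.\ each face lies in $O(n\,\E(\mathrm{Poi}(\mu)-k)_++\log^4n)$ lost blocks.}}
\end{equation}
If $\mu\le n^{-\Omega(1)}$ and $k$ is a large constant, then w.h.p.\ no blocks are lost.

\head{Entropy.} We write $\Ent$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and use freely the chain rule, data processing and Pinsker's inequality. We also need
\begin{equation}\label{DV}
\KL(\mu\|\nu)\ge\E_\mu\log g-\log\E_\nu g,\qquad \KL(\mu\|\nu)\ge\mu(A)\log\tfrac1{\nu(A)}-\log2,
\end{equation}
for positive functions $g$ and events $A$. The relative entropy of two Bernoulli laws satisfies
\begin{equation}\label{kl}
\kl(x,y)\ge x\log\tfrac{x}{ey},\qquad\text{and}\qquad \kl(x,y)\ge y/8\ \text{ if }x\le y/2.
\end{equation}

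\head{Greedy packings.} Let $h'=\binom{q+r}r$. Say $G$ is \emph{$(\theta,\delta)$-typical} if, for every set $F$ of at most $h'$ faces, the number of points $x$ with $f+x\in G$ for all $f\in F$ is $(1\pm\delta)\theta^{|F|}n$.

\begin{lemma}\label{greedy}
There are $\delta_0,C>0$ such that the following holds for small $c_0>0$ and $\zeta=n^{-c_0}$. If $\theta\ge\zeta$ and $G$ is $(\theta,\delta_0)$-typical, then $G$ has a random packing $M$ whose leave $L$ satisfies $\Delta(L)\le2\zeta\theta n$ and, for all $S$ and $U$,
\[
\pr(S\sub M,\ U\sub L)\le\left(C/(\theta^{h-1}D)\right)^{|S|}(C\zeta)^{|U|}.
\]
\end{lemma}

\begin{proof}
We begin with the boosting argument of \cite{GKLO}. Let $G'$ be $(d,2\delta_0)$-typical. Counting point by point, each of its edges lies in $(1\pm O(\delta_0))d^{h-1}D$ blocks of $G'$ and in $\Theta(d^{h'-1}n^q)$ complete $(q+r)$-sets, and each of its blocks lies in $O(d^{h'-h}n^r)$ such sets. Within a $(q+r)$-set, each edge is $\partial$ of a real combination of blocks \cite{Gottlieb}. Give each block of $G'$ weight $1/(d^{h-1}D)$, and correct the total at each edge by averaging these combinations over the complete $(q+r)$-sets containing it. This changes each weight by a factor $1\pm O(\delta_0)$. So there is a distribution on the blocks of $G'$ that covers each edge with probability exactly $h/|G'|$ and gives each block probability $O(1/(|G'|d^{h-1}D))$.

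Let $G_0=G$, and get $G_{i+1}$ from $G_i$ by removing a block drawn from this distribution. Put $y_i=|G_i|/|G|$. Stop when $y_i\le\zeta$, or earlier if $G_i$ is not $(\theta y_i,2\delta_0)$-typical. We claim that w.o.p., for all $F$ as above and all times $i_f$ reached by the process,
\begin{equation}\label{track}
|\{x: f+x\in G_{i_f}\ \forall f\in F\}|=(1\pm2\delta_0)\,n\textstyle\prod_{f\in F}\theta y_{i_f}.
\end{equation}
Let $V_i$ be this count with each $i_f$ replaced by $\min\{i,i_f\}$. If $j$ of the $i_f$ exceed $i$, then the next step removes each counted $x$ with probability $(jh+O(n^{-1/2}))/|G_i|$, and it removes at most $q$ of them. So, up to factors $n^{O(c_0)}$, the process $V_i/\prod_f y_{\min\{i,i_f\}}$ has steps at most $1$, drift at most $\sqrt n/|G_i|$, and conditional variances at most $n/|G_i|$. Since $\sum1/|G_i|=O(\log n)$, Freedman's inequality \cite{Freedman} shows that w.o.p.\ it moves by at most $n^{2/3}$. This gives \eqref{track}. In particular the process does not stop early, and we take $M$ to be its output conditioned on \eqref{track}.

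Now fix a packing $S$, a disjoint graph $U$, and a step at which each block of $S$ is to be chosen. For $u\in\partial S\cup U$, let $j(u)$ be the last time at which $u$ is required to be present. Under \eqref{track} and these requirements, for $i<j(u)$ only an $O(y_{j(u)}/y_i)$ fraction of the blocks of $G_i$ at $u$ contain another edge $u'$ with $j(u')\ge j(u)$. This is a condition on $G_i$ alone. When it holds, the next block meets $\{u:j(u)>i\}$ with probability at least
\[
z_i=\sum_{u:\,j(u)>i}\frac h{|G_i|}\bigl(1-O(y_{j(u)}/y_i)\bigr).
\]
We have $z_i\le1$ and $\sum_iz_i\ge\sum_u(\log(1/y_{j(u)})-O(1))$. Thus the unspecified steps contribute a factor at most $e^{|S|}\prod_uO(y_{j(u)})$ to the probability. A block specified for step $i$ contributes $O(1/(|G|y_i^h\theta^{h-1}D))$. Summing over at most $|G|$ steps for each block of $S$ gives the lemma.
\end{proof}

We fix $\delta_0$ and a sufficiently small $c_0$ for the rest of the paper.

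\section{Two coupling lemmas}\label{couplings}

For a probability vector $w$ on the faces, put $w(G)=\sum_fw_fd_G(f)$. The first lemma places most of a spread packing in a random set, where ``most'' is measured by weights that may depend on the packing. Its proof is a sequential coupling in the manner of Marton \cite{Marton}.

\begin{lemma}\label{buy}
Let $(M,w)$ be random, where $M$ is a packing with at most $\ell$ blocks on any face and $\pr(S\sub M)\le n\sigma^{|S|}$ for all $S$. Let $W$ be a $20p$-random set of blocks, possibly conditioned on an event of probability at least $1/n$. Then there is a coupling with
\[
\E\, w(\partial(M\sm W))=O(\ell\sigma/p+\log^2n).
\]
\end{lemma}

\begin{proof}
Let $F_i$ be the $2^i$ heaviest faces (all faces, for the last $i$), and let $R_i$ be the set of blocks containing a face of $F_i$. Let $\omega_i$ be the least power of $2$ that is at least $n^{-r}$ and at least every weight outside $F_{i-1}$, where $F_{-1}=\emptyset$. Then $\sum2^i\omega_i=O(1)$, and the sequence $\omega$ has entropy $O(\log^2n)$.

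Let $Z$ be the union of $M$ and an independent $p$-random set. Condition on a value of $(\omega,F_0,\dots,F_i)$, of probability $\pi$, and let $M'$ be a conditionally independent copy of $M$. The likelihood ratio of $Z\cap R_i$ against a $p$-random subset of $R_i$ has second moment
\[
\E\, p^{-|M\cap M'\cap R_i|}\le\E\sum_{S\sub M\cap R_i}\frac n\pi\Bigl(\frac\sigma p\Bigr)^{|S|}\le\frac n\pi\exp(2^i\ell\sigma/p).
\]
The logarithm of this bounds the corresponding relative entropy.

Reveal $\omega$. Then, for $i=0,1,\dots$, reveal $F_i$ and expose the blocks of $R_i\sm R_{i-1}$ one at a time, in both $Z$ and $W$. Let $a_Q$ and $b_Q$ be the conditional probabilities of $Q\in Z$ and $Q\in W$, and couple these two events monotonically. By convexity and the chain rule,
\[
\E\Bigl[\sum_{Q\in R_i}\kl(a_Q,p)\Bigm|\omega\Bigr]\le O\bigl(2^i(\ell\sigma/p+\log n)\bigr)+\log\tfrac1{\pr(\omega)},\qquad \E\sum_Q\kl(b_Q,20p)\le\log n.
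\]
If $Q\in Z\sm W$, then either $a_Q>10p$ or $b_Q<a_Q\le10p$. By \eqref{kl}, these outcomes have conditional probabilities at most $\kl(a_Q,p)$ and $4\kl(b_Q,20p)$ respectively. A block of $R_i\sm R_{i-1}$ has weight $O(\omega_i)$, and the lemma follows.
\end{proof}

The next observation is a form of the ``density-restoring partition'' of \cite{GPW}. Here $p$ is a positive function on the ground set, $p^S=\prod_{x\in S}p(x)$, and \emph{$p$-spread} has the obvious meaning.

\begin{lemma}\label{core}
Suppose $\pr(S\sub V)\le e^up^S$ for all $S$. Let $\xi$ be a discrete random variable and $\lambda>1$. Then there is a $U\sub V$, determined by $(V,\xi)$, such that $V\sm U$ is $\lambda p$-spread given $(\xi,U)$, and $\E|U|\le(u+\Ent(\xi)+1)/\log\lambda$.
\end{lemma}

\begin{proof}
Fix a value of $\xi$. Choose a maximal $U$ with $\pr(U\sub V\mid\xi)\ge(\lambda p)^U$, assign it to the outcomes with $U\sub V$, condition on the remaining outcomes, and repeat. Maximality gives the spread. If $z$ is the conditional mass remaining when $U$ is chosen, then $z(\lambda p)^U\le e^up^U/\pr(\xi)$. Now take logarithms and use $\E\log(1/z)\le1$.
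\end{proof}

In the main lemma, $X$ is a random reserve and $B$ is a set of edges needing to be covered. The difficulty is that $B$ may depend on $X$ in an arbitrary way. The graph $Z$ is another reserve, which is simply carried along.

\begin{lemma}\label{serve}
Let $A$ be a large constant, $\zeta\le\theta\le\beta\le\log^{-A}n$, $m=\beta\theta n$ and $\delta=\beta^{1/20}$. Let $X$ be a $\theta$-random subset of a graph $H$ with $\Delta(\KK\sm H)\le\beta n$. Suppose that on the same probability space we have:
\begin{itemize}
\item a graph $Z$, disjoint from $X$, that is $\sigma$-spread given $X$, where $\theta\le\sigma\le1/3$;
\item for $0\le i\le i_0=O(\log n)$, a graph $B_i$ and a set $F_i$ of faces, each of size at most $s_i=2^is_0$, where $s_0\ge1$. The $B_i$ are disjoint from $X$ and from each other, and their union $B$ has $\Delta(B)\le m$.
\end{itemize}
Then these can be coupled with independent uniform blocks $\tau(e)\supseteq e$ $(e\in\KK)$ so that, for some $B'\sub B$ and $Y_0,\dots,Y_{i_0}\sub X$, the blocks $\tau(e)$, $e\in B'$, form a packing whose other edges lie in $X\sm\bigcup Y_i$, and the following hold with $X^-=X\sm(\partial\tau(B')\cup\bigcup Y_i)$.
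\begin{itemize}
\item[(a)] Given $\tau$, the graph $X^-\cup Z$ is $O(\sigma\log n)$-spread.
\item[(b)] $\E|B_i\sm B'|\le\delta s_i+O(m\E|F_i|)$ and $\E|Y_i|\le\delta s_i$, and no edge of $Y_i$ contains a face of $F_i$.
\item[(c)] If $i_0=0$, then w.h.p.\ $\Delta(Y_0)=O(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\eps=\beta^{1/8}$ and $d=\theta^{h-1}D$.

\head{A property of $X$.} Given a graph $P$, call a block $Q\supseteq e$ \emph{open} at $e$ if its other edges lie in $H\sm P$. Let $a_eD$ be the number of open blocks at $e$, and let $x_e$ be the number of these whose other edges lie in $X$.

Let $\Delta(B^*)\le m$ and $|B^*|\le s$, and consider the pairs $(e,Q)$ with $e\in B^*$ and $Q\supseteq e$. Any given edge is an edge of $Q$ other than $e$ for $O(\beta\theta D)$ of these pairs, and any given $r+1$ points lie in $Q$ for $O(D/n)$ of them. So the overlap sum in Janson's inequality \cite[Thm.\ 2.14]{JLR} for $\sum_{e\in B^*}x_e$ is $O(\beta sd^2)$, and
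\[
\pr\Bigl(\sum_{e\in B^*}(a_e-x_e/d)>\eps s\Bigr)\le\exp[-\Omega(s\beta^{-3/4})].
\]
A union bound, which includes the subsets of $B^*$, now shows that w.o.p.
\begin{equation}\label{janson}
\textstyle\sum_{e\in B^*}(a_e-x_e/d)_+\le\eps s
\end{equation}
for all $s\ge1$, all such $B^*$, and all $P$ made up of at most $s\beta^{-1/2}$ edges together with the edges on at most $s$ faces.

\head{An ideal experiment.} Regard $X$ and $Z$ as lying in separate copies of $\KK$. Their union $V$ is $p$-spread, where $p$ is $\theta$ on the first copy and $\sigma$ on the second. We will reveal certain elements of $V$, which are then called \emph{pinned}. Put $\lambda_i=(1+\eps)^{i+1}$. For $i=0,\dots,i_0$ we perform three steps.

\emph{Step 1.} Reveal $B_i$ and $F_i$, and pin a set $U_i\sub V$ such that the unpinned part of $V$ is conditionally $\lambda_ip$-spread. (The set $U_i$ is specified below.)

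\emph{Step 2.} For each $e\in B_i$ in turn, generate an ideal choice $\tau'(e)$. Here $P$ consists of the currently pinned edges and the edges on faces of $F_i$. Each non-open block at $e$ has probability $1/D$. Each of the $x_e$ open blocks with other edges in $X$ has probability $\min\{1/d,a_e/x_e\}$, and if it is picked its other edges are pinned. With the remaining probability, which is $(a_e-x_e/d)_+$, the choice is \emph{null}.

Condition on the history through Step 1. For a possible outcome $t$ of Step 2 with $j$ non-null entries, let $b(t)=(\lambda_i^h/D)^j$. For any $S$ left unpinned by $t$, we have $\pr(\tau'=t,\ S\sub V)\le b(t)(\lambda_ip)^S$. Hence $u_i:=\log(b(\tau')/\pr(\tau'))$ is nonnegative, and
\[
\pr(S\sub V\mid\tau')\le e^{u_i}(\lambda_ip)^S.
\]

\emph{Step 3.} If $u_i\le1$, put $U_i'=\emptyset$. Otherwise pin the set $U_i'$ given by Lemma~\ref{core} with $\lambda=e$ and $\xi$ constant. Either way, the unpinned part of $V$ is now conditionally $e\lambda_ip$-spread, and $\E|U_i'|\le2\E u_i$.

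We get $U_0$ from Lemma~\ref{core} with $\lambda=1+\eps$ and $\xi=(B_0,F_0)$. For $i>0$ we apply that lemma to the conditional law at the end of the preceding Step 2, with $\lambda=1+\eps$ and $\xi=(U_{i-1}',B_i,F_i)$. Note that then $U_i\supseteq U_{i-1}'$.

We show by induction that $\E u_i\lesssim\eps s_i$. For the earlier indices we use only $\E u_j\le s_j$. By Lemma~\ref{core}, this makes the expected number of edges pinned by the end of the current Step 2 at most $s_i\eps^{-1}\log^{O(1)}n$. So that number exceeds $s_i\beta^{-1/2}$ with probability at most $\eps$. Apply \eqref{janson} with the final $P$ of Step 2, noting that the edges pinned during that step change $\sum a_e$ by $O(\beta\theta s_i)$. It follows that the expected number of null choices is $O(\eps s_i)$.

Let $\nu$ be the product law under which each choice is null with probability $1/n$ and is otherwise uniform. With all laws conditioned on the history through Step 1,
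\[
\E u_i+\E\,\KL(\tau'\|\nu)=\E\log\frac{b(\tau')}{\nu(\tau')}\le s_i(h\log\lambda_i+2/n)+O(\eps s_i\log n)\lesssim\eps s_i.
\]
Both terms on the left are nonnegative, which completes the induction. Also $\E|U_i'|\lesssim\eps s_i$, so the conditional entropy of $U_i'$ is $\lesssim\eps s_i$. Therefore
\begin{equation}\label{close}
\E\,\KL(\text{law of $\tau'$ given }U_i'\,\|\,\nu)\lesssim\eps s_i.
\end{equation}

\head{The coupling.} We generate the same experiment in a different order. After Step 1, draw $U_i'$ from its conditional law. Then draw the $\tau'(e)$, $e\in B_i$, one at a time from their conditional laws, coupling each maximally with the previously unexamined $\tau(e)$. After the last index, draw everything else from its conditional law. By \eqref{close} and the Pinsker and Cauchy--Schwarz inequalities, the expected number of $e\in B_i$ with $\tau'(e)\ne\tau(e)$ is $\lesssim\sqrt\eps\,s_i$.

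Let $B'$ consist of the $e$ for which $\tau'(e)$ is open and equals $\tau(e)$. Let $Y_i$ consist of the edges pinned by the other open choices $\tau'(e)$, $e\in B_i$. The expected number of non-open choices in $B_i$ is $\E\sum(1-a_e)=O(\beta s_i+m\E|F_i|)$. This gives (b).

The set $X^-\cup Z$ is revealed in $O(\log n)$ batches, namely the new elements of each $U_i$ and $U_i'$, and the final unpinned part. Each batch is drawn without further reference to $\tau$, and is a subset of the currently unpinned part of $V$, whose conditional law at that moment is $3\sigma$-spread. Summing over the ways of dividing a set among the batches gives (a).

For (c), any $j$ specified open choices all occur with conditional probability at most $(2/D)^j$. So the number of open choices containing a given face has $j$th factorial moment $O(m)^j$, and is $O(m)$ w.o.p.
\end{proof}

\section{Proof of Proposition~\ref{approx}}\label{secapprox}

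Say $(\alpha,k)$ is \emph{$\gamma$-good} if, for each $G$ with $\Delta(\KK\sm G)\le\alpha^{1/3}n$, with probability at least $1-\gamma$ the first $k$ choices contain a packing of $G$ whose leave has maximum degree at most $\alpha n$. Proposition~\ref{approx} follows from Lemma~\ref{start} and $O(\log\log n)$ applications of Lemma~\ref{round}.

\begin{lemma}\label{start}
For each fixed $A$ there is a $k=O(\log\log n)$ for which $(\log^{-A}n,k)$ is $o(1)$-good.
\end{lemma}

\begin{lemma}\label{round}
Let $A$ be a large constant and $\sqrt\zeta\le\alpha\le\log^{-A}n$. If $(\alpha,k)$ is $\gamma$-good, then $(\alpha^{1+1/200},k+O(1))$ is $(\gamma+\alpha^{1/400})$-good.
\end{lemma}

\head{Preview.} Both proofs improve the leave in many small stages. In each stage we set aside a random reserve, use all earlier stages to pack what is left, and then use new randomness on the reserve and part of the leave. To control all faces at once we use, for a parameter $\lambda$, the function
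\[
\Psi(E)=\lambda^{-1}\log\textstyle\sum_fe^{\lambda d_E(f)}
\]
and the probability vector $w$ with $w_f\propto e^{\lambda d_E(f)}$. Then $\Delta(E)\le\Psi(E)\le w(E)+r\lambda^{-1}\log n$. If $E'$ is obtained from $E$ by removing $E^-$ and adding $E^+$, each of maximum degree at most $1/\lambda$, then
\begin{equation}\label{soft}
\Psi(E')\le\Psi(E)-w(E^-)/2+2w(E^+).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{start}]
Let $\delta_1=\delta_0/(8h')$, $J=\log^{A+2}n$ and $\lambda=J/n$. Take constants $1\ll\Lambda\ll K$, and put
\[
\alpha_0=\delta_1/(32\Lambda),\qquad\alpha_j=\alpha_0(1-1/(8J))^j,\qquad\theta_j=\Lambda\alpha_j/J.
\]
Thus $\sum\theta_j\le\delta_1/4$. We stop at the first $j$ with $\alpha_j\le\frac12\log^{-A}n$, which is $O(J\log\log n)$. Let $W_0,W_1,\dots$ be independent random sets of blocks, of densities $O(1/D)$ for $W_0$ and $O(K/(JD))$ for the others. We prove the following by induction on $j$.
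\begin{quote}
\emph{If $\Delta(\KK\sm H)\le(\delta_1-2\sum_{1\le i\le j}\theta_i)n$, then with probability $1-O((j+1)/n)$ the set $W_0\cup\dots\cup W_j$ contains a packing of $H$ whose leave $E$ has $\Psi(E)\le\alpha_jn$.}
\end{quote}
The lemma then follows from \eqref{overflow}, with $\mu=O(\log\log n)$ and $k$ a large multiple of $\mu$.

For $j=0$, run the process of Lemma~\ref{greedy} on $H$ until $y_i\le\alpha_0/4$. Each step gives each block probability $O(n^{-q})$. So w.o.p.\ the process can be simulated by rejection sampling from $O(N)$ independent uniform blocks, and hence within $W_0$.

For $j\ge1$, write $\theta=\theta_j$ and let $X$ be a $\theta$-random subset of $H$. Mark each edge of $X$ with probability $\delta_1$, its \emph{mark} being a uniformly random subset of itself. W.o.p.\ the following hold:
\begin{itemize}
\item $\Delta(X)\le2\theta n$;
\item every graph between the unmarked part of $X$ and $X$ is $(\theta,\delta_0)$-typical;
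\item for any set $F$ of at most $2h$ faces, with a subset of each prescribed, there are $\Theta(\theta^{|F|}n)$ points $x$ such that each $f+x$ is in $X$ and has the prescribed subset as its mark.
\end{itemize}
Call $X$ \emph{good} if these hold and $W_0\cup\dots\cup W_{j-1}$ contains a packing of $H\sm X$ whose leave $E$ has $\Psi(E)\le\alpha_{j-1}n$. At the cost of adding $O(1/n)$ to the failure probability, we may fix $W_0,\dots,W_{j-1}$ so that $X$ is good with probability at least $1/n$. Condition on $X$ being good, and let $w$ be the weights given by $E$.

With probability $1/J$, each $e\in E$ picks a block, uniformly among the $\Theta(\theta^{h-1}D)$ blocks at $e$ in which every other edge $u$ lies in $X$ with mark $u\cap e$. Suppose picks at $e$ and $e'$ share an edge $u$, and let $|e\cap e'|=i$. Then $u\cap e=u\cap e'$. The number of such pairs of blocks with intersection exactly $u$, and with $u\supseteq e\cap e'$, is $O(\theta^{2h-3}D^2n^{i-r})$, counting point by point. The remaining pairs span fewer points and are negligible. So the pick at $e$ shares an edge with another pick with probability
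\[
\textstyle\sum_{i<r}O(\alpha_jn^{r-i}/J)\cdot O(n^{i-r}/\theta)=O(1/\Lambda)\le1/4.
\]
Let $M_1$ consist of the picks sharing no edge with another pick. Get $M_2$ by applying Lemma~\ref{greedy} to $X\sm\partial M_1$, and let $M=M_1\cup M_2$.

A specified block of $M_1$ requires $h-1$ specified edges in $X$, and given $X$ it costs a factor $O(1/(J\theta^{h-1}D))$ in probability. A specified block of $M_2$ requires $h$ edges in $X$ and costs $O(1/(\theta^{h-1}D))$. So $\pr(S\sub M)\le n\sigma^{|S|}$ with $\sigma=O(1/(JD))$. Each face lies in at most $2\theta n$ blocks of $M$.

Take $W_j$ to be $20K\sigma$-random. Suppose our assertion fails with conditional probability at least $1/n$, condition $W_j$ on failure, and couple as in Lemma~\ref{buy}. Adding $M\cap W_j$ to the packing of $H\sm X$ gives a packing of $H$. Its leave $E'$ arises from $E$ by removing $E^-=E\cap\partial M$ and adding $E^+=(X\sm\partial M)\cup\partial(M\sm W_j)$. By \eqref{soft},
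\[
\E\Psi(E')\le\Bigl(1-\frac3{8J}\Bigr)\alpha_{j-1}n+O\Bigl(\frac{n\log n}{J^2}+\frac{\theta n}K+\zeta\theta n+\log^2n\Bigr)\le\alpha_jn.
\]
This contradicts the conditioning.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{round}]
Put $\alpha'=\alpha^{1+1/200}$ and
\[
\beta=\alpha^{1/3},\quad J=1/\alpha,\quad\theta=2\alpha^{2/3}/J,\quad m=\beta\theta n=2\alpha n/J,\quad\delta=\beta^{1/20},\quad\lambda=1/(4\theta n\log n).
\]
Partition $\KK$ uniformly at random into $A_1,\dots,A_J$. Let $\tau(e)$ be the $(k+1)$st choice of $e$, and let $W_1,\dots,W_J$ be independent $20p$-random sets of blocks, with $p=\alpha^{1/6}/(JD)$.

A \emph{$j$-solution} for a graph $H$ is a packing of $H$ that uses only the first $k$ choices, the $\tau(e)$ with $e\in A_1\cup\dots\cup A_j$, and $W_1\cup\dots\cup W_j$, together with a partition of its leave into graphs $E$ and $R$. We require $E\sub A_{j+1}\cup\dots\cup A_J$, and $\Delta(E\cap A_i)\le m$ for all $i$. Let $g_j(H)$ be the minimum of $\min\{\Psi(R),\alpha'n/2\}$ over $j$-solutions.

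Suppose $\Delta(\KK\sm H)\le\beta n$. Our hypothesis and a Chernoff bound give
\begin{equation}\label{g0}
\E g_0(H)\le\gamma\alpha'n/2+O(\lambda^{-1}\log n).
\end{equation}
Let $X$ be a $\theta$-random subset of $H$, and let $Z$ be a $(\theta\log n)$-random subset of $H\sm X$. We claim that
\begin{equation}\label{gj}
\E g_j(H)-\E g_{j-1}(H\sm(X\cup Z))\lesssim\sqrt\delta\,m.
\end{equation}

Fix the randomness used by $(j-1)$-solutions. For each $(X,Z)$, take an optimal $(j-1)$-solution for $H\sm(X\cup Z)$, with leave $E\cup R$. Order the faces by decreasing weight, using the weights $w$ given by $R$. Let $B=E\cap A_j$. Let $B_i$ consist of the edges of $B$ whose earliest face has rank in $(2^{i-1},2^i]$, and let $F_i$ be the first $\lfloor\sqrt\delta\,2^i\rfloor$ faces. Apply Lemma~\ref{serve} with $s_i=2^im$.

The face of rank $x$ has weight at most $1/x$. So an edge of $B_i$ has weight $O(2^{-i})$, and an edge of $Y_i$ has weight $O(2^{-i}/\sqrt\delta)$. By part (b) of that lemma,
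\[
\E\, w\bigl((B\sm B')\cup\textstyle\bigcup Y_i\bigr)\lesssim\sqrt\delta\,m.
\]

W.o.p.\ every graph between $Z$ and $X\cup Z$ is $(\theta\log n,\delta_0)$-typical. In that case get $M$ by applying Lemma~\ref{greedy} to $X^-\cup Z$, and otherwise let $M=\emptyset$. By Lemma~\ref{serve}(a), given $\tau$ the packing $M$ is $\sigma$-spread with $\sigma\lesssim\theta/D$. For each value of $\tau$, couple with $W_j$ as in Lemma~\ref{buy}. Then the part of $X^-\cup Z$ not covered by $M\cap W_j$ has expected weight $\lesssim\theta n(\zeta+\sigma/p)\lesssim\alpha^{1/6}m$.

Add $\tau(B')$ and $M\cap W_j$ to the packing, and put the uncovered edges of $B\cup X\cup Z$ into $R$. This is a $j$-solution for $H$. The couplings preserve the law of $(X,Z)$ and that of $(\tau,W_j)$, so \eqref{soft} gives \eqref{gj}.

Now let $\Delta(\KK\sm G)\le(\alpha')^{1/3}n$ and apply \eqref{gj} for $j=J,\dots,1$. The successive reserves w.o.p.\ have total degree $O(\alpha^{2/3}n\log n)$, so all the graphs that arise qualify as $H$. With \eqref{g0}, this gives
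\[
\E g_J(G)-\gamma\alpha'n/2\lesssim\alpha^{1+1/120}n.
\]
A $J$-solution has $E=\emptyset$. So by Markov's inequality, with probability at least $1-\gamma-\frac12\alpha^{1/400}$ there is a $J$-solution whose leave has degree at most $\alpha'n/2$. Finally, \eqref{overflow} with $\mu=20\alpha^{1/6}$ places $\bigcup W_j$ within $O(1)$ further choices, and the lost blocks add at most $\alpha^2n$ to the degree of the leave.
\end{proof}

\section{Proof of Proposition~\ref{absorb}}\label{secabsorb}

In this section implicit constants may depend on $c$. Put $\eta_0=n^{-c}$, $R=\eta_0^{-1/(20h)}$, and
\[
\lambda=R^2\eta_0/D,\qquad\rho=R^5\eta_0,\qquad b_0=R^7\eta_0/D,\qquad p=R/(\eta_0^{h-1}D),\qquad p^*=2R^3p.
\]
These $\rho$ and $p^*$ satisfy the stated bounds. Independently give each block of $P^*$ at most one \emph{label} from $\{1,\dots,\log^2n\}$, each label having probability $2/R$. Let $T_a$ be the set of blocks of $T$ with label $a$. An integer combination of blocks is \emph{$\eta$-bounded} if, counting with absolute multiplicity, it has at most $\eta n$ blocks on any face and at most $\eta\sqrt n$ on any edge.

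\head{Preview.} We write $L=\partial\Phi$ for an integer combination $\Phi$, and repeatedly shrink $\Phi$ by exchanging blocks of $T$ for blocks of $W^*$. Lemma~\ref{transfer} shows that it is enough, for each fixed $\Phi$, to find a suitable exchange with probability $n^{-\eps\|\Phi\|}$ in a sparser model. To do this we rewrite $\Phi$ in terms of a bounded number of classes of random blocks. Each class is hidden among many random copies of itself, and the resulting packing is then resampled given its edge set. The resampling is modeled on the proof of the spread lemma in \cite{MNSZ}.

\medskip

A random set $P$ is \emph{$x$-thin} if $\pr(Q\in P\mid P\sm\{Q\})\le x$ for every $Q$. Mixtures of $x$-thin laws are $x$-thin, and the parameters add under independent unions. A \emph{source} is a triple $(P,B,W)$ of independent sets of blocks, with $P$ $\lambda$-thin, $B$ $b_0$-random and $W$ $Rp$-thin.

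By a \emph{pair} $(T_0,Z_0)$ we mean a set $T_0$ of blocks and a multiset $Z_0$ of blocks with multiplicities at most $h+1$. It \emph{fits} $(P,B,W)$ if $T_0\sub P$, no block of $T_0$ shares an edge with another block of $P\cup B$, and $Z_0$ is supported on $W$. Let $\mathcal E$ be the event, which holds w.h.p., that no edge lies in more than $\log n$ blocks of $P^*$.

\begin{lemma}\label{transfer}
Let $\mathcal F$ be a family of pairs, and suppose that for some source, some member of $\mathcal F$ fits with probability at least $n^{-t}$, where $t>0$. Then for a suitable constant $C$ and any label $a$, the probability that $\mathcal E$ holds and
\[
|T_0\sm T_a|+|Z_0\sm W^*|>Ct\quad\text{for all }(T_0,Z_0)\in\mathcal F
\]
is at most $\exp(-t\sqrt R)$.
\end{lemma}

\begin{proof}
Suppose not. Condition the source on the existence of a fitting member, and condition the labelled $(P^*,W^*)$ on the stated event. The relative entropies of the conditioned laws are at most $u=t\log n$ and $v=t\sqrt R$ respectively.

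Expose the blocks one at a time in both experiments. At $Q$, let $x\le y$ be the conditional probabilities of $Q\in P$ and $Q\in P\cup B$. Let $x^*\le y^*$ be those of ``$Q$ has label $a$'' and $Q\in P^*$. Decide all four events by comparing one uniform variable with these four numbers. Without the conditioning we would have $x\le\lambda$, $y\ge b_0$, $x^*=2R^2\lambda$ and $y^*=b_0/R^2$. So the chain rule and \eqref{kl} bound the expected numbers of blocks of the following kinds:
\begin{itemize}
\item[(i)] $Q\in P$ with $x>R\lambda$: at most $O(u/\log R)$;
\item[(ii)] $Q\in P$ with $x\le R\lambda$ and $x^*<R^2\lambda$: at most $O(v/R)$;
\item[(iii)] $Q\in P^*\sm(P\cup B)$ with $y^*\le b_0/R$: at most $O(u/R)$;
\item[(iv)] $Q\in P^*$ with $y^*>b_0/R$: at most $v$.
\end{itemize}
Call the blocks of $P$ not in (i) or (ii) \emph{regular}. They have label $a$. Moreover, given the whole labelled $P^*$, each of its blocks is regular with probability at most $1/R$.

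Let $(T_0,Z_0)$ be a fitting member. A regular block of $T_0$ lies in $T_a$ unless it shares an edge with a block of kind (iii) or (iv). Since $T_0$ is a packing, kind (iii) spoils $O(u/R)$ blocks in expectation. By $\mathcal E$, kind (iv) spoils $O(v\log n/R)$.

Now couple $W$ and $W^*$ in the same way. The analogues of (i) and (ii) give $\E|W\sm W^*|=O(u/\log R+v/R)$. All these bounds are $O(t)$, a contradiction if $C$ is large.
\end{proof}

Now let $K$ be a large constant and $\eps=e^{-K/2}$. Dependence on $K$ is shown by writing $O_K$, and $\gamma$ stands for any quantity of the form $O(e^{-K})+o(1)$. Fix $\eta\in[\eta_0,R\eta_0]$ and an $\eta$-bounded $\Phi$ for which $\partial\Phi$ is a graph and $s:=\|\Phi\|\ge1$. Thus for $i<r$ any $i$-set lies in at most $\eta n^{r-i}$ blocks of $\Phi$.

\head{The gadget.} We use a clique exchange configuration as in \cite{K24}. This is an $r$-uniform hypergraph $\Omega$ with decompositions $\Upsilon^+$ and $\Upsilon^-$ and a \emph{root} $Q_0\in\Upsilon^+$. For an edge $e\sub Q_0$, the \emph{petal} $Q_e$ is the block of $\Upsilon^-$ containing $e$. The sets $Q_e\sm e$ are disjoint from $Q_0$ and from each other. Furthermore, an edge of $\Omega$ meeting $Q_e\sm e$ contains no point of the root or of a petal, other than points of $Q_e$.

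To construct it, start with the complete $q$-partite $r$-uniform hypergraph whose parts are copies of a field with at least $q$ elements. Decompose it using the evaluations of the polynomials of degree less than $r$ at $q$ distinct elements, and also using their translates by $z=(0^r,1^{q-r})$. The blocks $0$ and $z$ meet in exactly one edge. Given a block $Q$ of the current $\Upsilon^-$ and an edge $e\sub Q$, we may glue on a new copy of this basic configuration, identifying $0$ with $Q$ and $0\cap z$ with $e$, and cancel the two identified blocks. Take $Q_0=0$ in the first copy, and do this twice for each $e\sub Q_0$, each time at the current block of $\Upsilon^-$ containing $e$.

\head{The template.} Regard $\Phi$ as a list of $s$ signed blocks. At each edge $e$, match every negative block containing $e$ to a different positive one. One positive block remains unmatched if $e\in\partial\Phi$, and none otherwise. Attach to each block of $\Phi$ a gadget rooted there, whose other points are new (\emph{free}) points, except that two blocks matched at $e$ share their petal at $e$. Such gadgets are \emph{adjacent}. The unshared petals are \emph{grips}, and there is one for each edge of $\partial\Phi$.

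Blocks other than roots and petals are \emph{inner}. An inner block gets the sign of its root if it is in $\Upsilon^-$, and the opposite sign otherwise. Then
\begin{equation}\label{template}
\partial\Phi=\partial(\text{grips})+\partial(\text{positive inner blocks})-\partial(\text{negative inner blocks}).
\end{equation}
An inner block has at most $r-1$ points in its root. Every \emph{free edge} (an edge with a free point) lies in exactly one negative inner block. If two free edges share a free point, then their non-free points lie in a single block of $\Phi$.

Partition the inner blocks into $O(1)$ \emph{classes}, each of one sign, so that no class has two blocks from equal or adjacent gadgets. Color each free edge by the class of its negative block.

Let $\chi$ be a uniformly random coloring of $\KK$ with these colors, conditioned on the following w.o.p.\ event: for any at most $|\Omega|$ faces $f$, a positive proportion (bounded away from zero) of the points $x$ give the edges $f+x$ any prescribed colors. Given $\chi$, we define a random map $\Gamma$ of the free points to $[n]$, one \emph{piece} at a time. First place the petals independently. Each is uniform among its injective color-preserving placements that avoid the roots of its gadgets. A gadget \emph{fails} if the free points of two of its petals collide, which has probability $O(1/n)$. For each other gadget, independently place its remaining points (its \emph{interior}) uniformly, subject to the gadget being embedded injectively with its colors preserved. The inner blocks of failed gadgets are omitted. This changes \eqref{template} by a signed root and $h$ signed petals for each failure.

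Given $\chi$, the blocks of any one class are independent. Given $\chi$ and any placed petals, any $j=O(1)$ other free points take prescribed values with probability $O(n^{-j})$.

\head{Hiding a class.} Let $t=\lceil\eta n^r/s\rceil$. Let $\pi_1$ be the identity, and let $\pi_2,\dots,\pi_t$ be independent uniform permutations of $[n]$. Let $B$ be $b_0$-random, and put $\xi=(\chi,\pi,B)$.

Each class has $t$ \emph{copies}. Copy 1 is its image under $\Gamma$. For $a\ge2$, copy $a$ is its image when the construction is run for $\pi_a\Phi$ with the same $\chi$. Given $\xi$, these runs are independent for different copies and different classes. Delete a block from a copy if some subset $U$ of its root points lies in more than $K\eta n^{r-|U|}$ blocks of $\pi_1\Phi,\dots,\pi_t\Phi$. Also delete each block independently with probability $1/\log n$.

The number of blocks on $U$, divided by $\eta n^{r-|U|}$, is a sum of independent variables in $[0,1]$ with total mean $O(1)$. So each block of copy 1 is deleted or omitted with probability at most $\gamma$.

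Given $\xi$, for $j\ge r-1$ the expected number of surviving blocks containing a given $j$-set is $O(K\eta n^{r-j})$. Hence the set $P$ of surviving blocks in all copies of a class is $O(K\eta\log n/D)$-thin, and this parameter is $o(\lambda)$. By Chernoff bounds, w.h.p.\ each such $P$ is $O(K\eta)$-bounded, as is the image under $\Gamma$ of all petals and inner blocks.

We need one further estimate.
\begin{equation}\label{cover}
\parbox{0.86\textwidth}{\emph{Condition on $\xi$ and on $O(1)$ petals. For any set $E$ of at most $|\Omega|$ edges, the probability that each edge of $E$ lies in a surviving block of some copy $a\ge2$, or is the image of a free edge having no free point in those petals, is $O_K(\eta^{|E|})$.}}
\end{equation}
Indeed, a given edge is covered in $O_K(\eta)$ ways in expectation. Two given edges lie in one surviving block with probability $O_K(1/n)$. They are the images of free edges sharing a free point with probability $O(n^{-1/2})$. To see this, suppose $i$ of their at least $r+1$ points are root points. For $i<r$ there are $O(n^{r-i})$ possibilities, each of probability $O(n^{i-r-1})$. For $i\ge r$ there are $O(\sqrt n)$ possibilities, each of probability $O(1/n)$. In the absence of such coincidences the probabilities multiply, up to a constant factor. Since $c$ is small, \eqref{cover} follows.

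For each class, let $Z$ consist of the blocks of $P$ that share no edge with another block of $P\cup B$. Let $W$ be a new $p$-random set, and let $V=(\partial Z,Z\cup W)$. Let $(P',W')$ be a conditionally independent copy of $(P,W)$ given $(\xi,V)$, and define $Z'$ from $P'$ as $Z$ was defined from $P$. Thus
\[
\partial Z'=\partial Z\qquad\text{and}\qquad Z'\cup W'=Z\cup W.
\]
Write $\CC$ for copy 1 of the class, after deletions, as an indexed list.

\begin{lemma}\label{exchange}
For a class with $s'$ blocks,
\[
I(\CC;V\mid\xi)\le s'\log\tfrac1{p\eta^h}+O(s)\qquad\text{and}\qquad\E|(\CC\cap Z)\sm Z'|\ge s'-\gamma s.
\]
\end{lemma}

\begin{proof}
We have $|Z|\le ts'$. Comparing the law of $Z\cup W$ given $Z$ with that of $W$, we see that $Z\cup W$ carries information at most $ts'\log(1/p)$ about the copies. Also
\[
\Ent(\partial Z)\le hts'\log\frac{eN}{hts'}\le hts'\log\frac{es}{\eta s'}.
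\]
By symmetry, $I(\CC;V\mid\xi)$ does not change if $\pi_1$ is also made uniform. The copies are then exchangeable, and they are independent given $\xi$. So $t\,I(\CC;V\mid\xi)$ is at most the information that $V$ carries about all of them. This gives the first assertion.

For a block $Q$, let
\[
g(Q)=1+\frac{\mathbf 1\{Q\in W',\ \partial Q\sub\partial Z'\}}{p\eta^h}+\frac D\eta\,\mathbf 1\{Q\in Z'\},
\]
and let $g=1$ at a missing entry of $\CC$. For fixed $Q$ we have $\E[g(Q)\mid\xi]=O_K(1)$, using \eqref{cover}. The entries of $\CC$ are independent given $\xi$, so \eqref{DV} gives
\[
I(\CC;V\mid\xi)\ge\textstyle\E\sum_{Q\in\CC}\log g(Q)-O_K(s).
\]
Now $D/\eta\ge R/(p\eta^h)$. So $g(Q)\ge1/(p\eta^h)$ for $Q\in Z$, and $g(Q)\ge R/(p\eta^h)$ for $Q\in Z\cap Z'$. With probability at least $1-\gamma$, a given entry of $\CC$ lies in $Z$ and differs from all other entries. Comparison with the first assertion gives $\E|\CC\cap Z\cap Z'|\log R\le\gamma s\log n$, and the second assertion follows.
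\end{proof}

Call a multiset $\mathcal S$ of at most $s$ blocks \emph{soluble} if, for some source, with probability at least $1/2$ some pair $(T_0,Z_0)$ fits and satisfies
\[
\partial\mathcal S+\partial T_0=\partial Z_0+\partial\Xi,\qquad\|\Xi\|\le\eps s,
\]
where $\Xi$ is an integer combination of blocks and $T_0,Z_0,\Xi$ are $O(K\eta)$-bounded.

\begin{lemma}\label{reduce}
For some source, with probability at least $n^{-\eps s}$ some pair $(T_0,Z_0)$ fits and satisfies
\[
\partial\Phi+\partial T_0=\partial Z_0+\textstyle\sum_j\partial\mathcal S_j+\partial\Xi,\qquad\|\Xi\|\le\eps s,
\]
where the $\mathcal S_j$ are $O(1)$ soluble multisets and $T_0,Z_0,\Xi$ are $O(K\eta)$-bounded.
\end{lemma}

\begin{proof}
The $\mathcal S_j$ will be the images under $\Gamma$ of the positive classes. For such a class, the pair $(T_0,Z_0)=(Z\sm(Z'\cup\CC),\,Z'\sm Z)$ satisfies $\partial((\CC\cap Z)\sm Z')+\partial T_0=\partial Z_0$. It fits the triple formed by copies $2,\dots,t$, $B$ and $W$, and this triple is a source given $(\chi,\pi,\Gamma)$. So by Lemma~\ref{exchange} and Markov's inequality, all the $\mathcal S_j$ are soluble with probability $1-O(\eps)$.

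Now index the negative classes by $j$, performing their resamplings independently, and put
\[
T_0=\textstyle\bigcup_j(Z_j'\sm Z_j),\qquad Z_0=\text{grips}+\bigcup_j\bigl(Z_j\sm(Z_j'\cup\CC_j)\bigr).
\]
By \eqref{template} and Lemma~\ref{exchange}, the required identity and bounds hold with probability $1-O(\eps)\ge1/2$.

Get $W_j''$ from $W_j'$ by independently deciding anew, with probability $p$, whether each block of $\CC_j$ is present. Let $W_0$ be the union of the grips and a new $p$-random set. Blocks of different negative classes have different colors and so are edge-disjoint. Thus $(T_0,Z_0)$ fits
\begin{equation}\label{triple}
\bigl(\textstyle\bigcup_jP_j',\ B,\ W_0\cup\bigcup_jW_j''\bigr).
\end{equation}

Let $Y=((P_j',W_j'')_j,W_0)$. Let $\nu_\xi$ be the product of the conditional laws of the $(P_j,W_j)$ given $\xi$ and the law of a $p$-random set. If $Y$ had law $\nu_\xi$ given $\xi$, then \eqref{triple} would be a source. So by \eqref{DV} it is enough to show that $\E\,\KL(Y\mid\xi\,\|\,\nu_\xi)\le\gamma s\log n$. With $\Theta$ recording $\Gamma$ and the deletions from the first copies,
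\begin{equation}\label{split}
\E\,\KL(Y\mid\xi\,\|\,\nu_\xi)=\E\,\KL(Y\mid\xi,\Theta\,\|\,\nu_\xi)-I(Y;\Theta\mid\xi).
\end{equation}
Let $s^-$ be the number of negative inner blocks, and put $\Lambda=hs^-\log(1/\eta)+|\partial\Phi|\log(1/p)$.

Given $(\xi,\Theta)$, the components of $Y$ are independent. The relative entropy of $W_0$ is at most $|\partial\Phi|\log(1/p)$. That of $(P_j',W_j')$ has mean at most $I(\CC_j;V_j\mid\xi)$. By the chain rule, passing to $W_j''$ reduces the latter by at least $\E|\CC_j\cap W_j'|\log(1/p)-s\log2$. Since $(\CC_j\cap Z_j)\sm Z_j'\sub W_j'$, Lemma~\ref{exchange} shows that the first term on the right of \eqref{split} is at most $\Lambda+\gamma s\log n$.

For the second term, let $G=\bigcup_j\partial Z_j'=\bigcup_j\partial Z_j$, which is determined by $(\xi,Y)$. The edges of a piece are the free edges whose placement it completes. Call a placement of the piece \emph{visible} if these edges lie in $G$ and, in the case of a grip, the block lies in $W_0$. The expected number of pieces that are absent or not visible is at most $\gamma s$.

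Consider a piece with $i$ edges. Condition on $\xi$ and, if it is an interior, on its petals, and take a conditionally independent second placement of it. With probability $1-O(1/n)$ its new points avoid the images of the $O(1)$ gadgets containing those petals. So by \eqref{cover} its edges lie in $G$ with probability $O_K(\eta^i)$. For a grip, the probability that the second placement is visible is $O_K(p\eta^i)+O(1/D)=O_K(p\eta^i)$, where the second term allows for its being one of the actual grips.

Apply the chain rule over the pieces, petals first, and use \eqref{DV} for each. (Given $\xi$ and its own petals, a piece is independent of the earlier ones.) Since there are $hs^-$ free edges in all, we get $I(Y;\Theta\mid\xi)\ge\Lambda-\gamma s\log n$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{absorb}]
For each $s$ there are $n^{O(s)}$ possibilities for $\Phi$ and for a soluble multiset. So w.h.p.\ Lemma~\ref{transfer}, with $t=\eps s$, supplies a nearly available pair for each of the corresponding families, simultaneously for all $s$, all labels, and all $\eta$ in the sequence used below.

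Given $\Phi$, apply this first to the family of Lemma~\ref{reduce}, and then to each resulting $\mathcal S_j$, using a new label each time. Move the unavailable blocks into the error term. We obtain
\[
\partial\Phi+\partial T_0=\partial Z_0+\partial\Phi',\qquad\|\Phi'\|=O(\eps s),
\]
where $T_0\sub T$ uses only the new labels, $Z_0\ge0$ is supported on $W^*$, and $Z_0$ and $\Phi'$ are $O(K\eta)$-bounded. If $\partial\Phi'$ is negative at some edge, then $Z_0$ has a block containing that edge, which we move to $\Phi'$. After $O(\eps s)$ such moves, $\partial\Phi'\ge0$. So for large $K$ we have $\|\Phi'\|\le e^{-K/3}\|\Phi\|$, and $\Phi'$ is $C_0K\eta$-bounded with $C_0$ independent of $K$.

Let $L$ be as in the proposition. The difference of the two decompositions in Theorem~\ref{DP} is an $\eta_0$-bounded $\Phi_0$ with $\partial\Phi_0=L$. Iterate the step above with $\eta=(C_0K)^i\eta_0$. After $i$ steps,
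\[
L+\partial T^{(i)}=\partial Z^{(i)}+\partial\Phi_i,
\]
with $T^{(i)}\sub T$, with $Z^{(i)}\ge0$ supported on $W^*$, and with $\partial\Phi_i\ge0$. The left side is a graph, so $\partial\Phi_i$ is a graph. We reach $\Phi_i=0$ within $1+3rK^{-1}\log n$ steps. For large $K$, throughout these steps $\eta\le R\eta_0$ and unused labels remain. At the end, $Z^{(i)}\cup(T\sm T^{(i)})$ decomposes $L\cup\partial T$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

Take $c\le c_0/3$ as in Proposition~\ref{absorb}, and take $\alpha$ and $k$ from Proposition~\ref{approx} with $a\le c/3$. Put
\[
\beta=\alpha^{1/3},\qquad\theta_0=\alpha^{1/2},\qquad\theta_t=C^t\alpha^{2/3}\ \ (t\ge1),\qquad s_t=\beta^{t/40}N,
\]
where $C$ is a large constant. Let $t_*=O(1)$ be the first $t$ with $s_t<1$. We first use $t_*$ further choices to make the whole leave spread, and then finish with Theorem~\ref{FKNP}.

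\head{A spread leave.} For each graph $H$ and $t\le t_*$ we define a random packing of $H$ within the first $k+t$ choices, with its leave partitioned as $Z_t\cup E_t$. Call the outcome \emph{successful} if $|E_t|\le s_t$ and $\Delta(E_t)\le\beta\theta_{t+1}n$.

For $t=0$, let $Z_0$ be a $\theta_0$-random subset of $H$, and pack $H\sm Z_0$ so as to minimize the maximum degree of the leave $E_0$. For $t\ge1$, if $\Delta(\KK\sm H)>\beta n$, use the empty packing with $Z_t=\emptyset$. Otherwise let $X_t$ be a $\theta_t$-random subset of $H$, and run the construction for $t-1$ on $H\sm X_t$. Conditionally on the first $k+t-1$ choices, apply Lemma~\ref{serve} to the $(k+t)$th choices, with $X=X_t$, $Z=Z_{t-1}$, $i_0=0$, $F_0=\emptyset$ and size bound $s_{t-1}$. Take $B=E_{t-1}$ if the inner outcome is successful, and $B=\emptyset$ otherwise. Add $\tau(B')$ to the packing, and set
\[
Z_t=X^-\cup Z_{t-1},\qquad E_t=(E_{t-1}\sm B')\cup Y_0.
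\]
By part (a) of the lemma, $Z_t$ is $O(\theta_0\log^tn)$-spread given the choices. The coupling preserves the joint law of $X_t$ and the inner outcome. So by parts (b) and (c), each level adds only $o(1)$ to the probability of failure.

Let $P^*,T,W^*$ be as in Proposition~\ref{absorb}, independent of the choices, and run the construction with $H=\KK\sm\partial T$ and $t=t_*$. The graphs $\partial T$, $X_t$ and $Z_0$ w.h.p.\ have total degree $o(\beta n)$, so Proposition~\ref{approx} applies at level $0$. Thus w.h.p.\ $E_{t_*}=\emptyset$, and the leave is $Z:=Z_{t_*}$.

This graph is divisible, since $n$ is admissible. It lies between $Z_0$ and $Z_0\cup\bigcup X_t$, so it is w.h.p.\ $(\theta_0,\delta_0)$-typical. Lemma~\ref{greedy} gives a packing $M_1$ of $Z$ whose leave $L$ has $\Delta(L)\le n^{1-2c}$. Proposition~\ref{absorb} then w.h.p.\ gives a decomposition $M_2\sub T\cup W^*$ of $L\cup\partial T$. So $M=M_1\cup M_2$ completes a packing within the first $k+t_*$ choices to a Steiner system.

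\head{The completion is spread.} We first check that w.h.p., for each set $F$ of at most $h$ faces,
\begin{equation}\label{upper}
|\{x:f+x\in\partial P^*\ \forall f\in F\}|=O(\rho^{|F|}n).
\end{equation}
W.o.p.\ only $O(\log n)$ blocks of $P^*$ contain two faces of $F$. Each counted $x$ outside these blocks is witnessed by $|F|$ distinct blocks of $P^*$, and a block serves at most $q$ points $x$. The probability that there are $j$ disjoint witnesses is at most $(\rho^{|F|}n)^j/j!$. This gives \eqref{upper}.

Suppose a graph $U$ is contained in some $\partial P^*$ satisfying \eqref{upper}. Then each of its edges lies in $O(\rho^{j-1}D)$ blocks having exactly $j$ edges in $U$, so the expected number of these in $P^*$ is $O(\rho^j)$. Cover $U$ by repeatedly selecting a block at its first uncovered edge. For any packing $S$ edge-disjoint from $U$, this gives
\[
\pr\bigl(S\sub T,\ U\sub\partial T,\text{ and \eqref{upper} holds}\bigr)\le(\rho/D)^{|S|}\,O(\rho)^{|U|}.
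\]

W.h.p.\ the first $k+t_*$ choices are such that, with conditional probability at least $1/2$, the construction of $M$ succeeds and \eqref{upper} holds. Fix such choices and condition on this event. Before this last conditioning, $Z$ is $\sigma$-spread given $P^*$, with $\sigma\lesssim\theta_0$, and $W^*$ is independent of $(P^*,Z,M_1)$.

If $S\sub M$, then $S$ can be partitioned into $S_1\sub M_1$, $S_2\sub T$ and $S_3\sub W^*$, and $\partial S_3$ can be partitioned into $U_1\sub L$ and $U_2\sub\partial T$. There are $O(1)^{|S|}$ such partitions, and each occurs with probability at most
\[
2\cdot O\Bigl(\frac{\sigma^h}{\theta_0^{h-1}D}\Bigr)^{|S_1|}\Bigl(\frac\rho D\Bigr)^{|S_2|}(p^*)^{|S_3|}\,O(\zeta)^{|U_1|}\,O(\rho)^{|U_2|}.
\]
Here $\zeta\le\rho\le n^{-c/2}$, $p^*\rho^h\le n^{-c/2}/D$ and $|U_1|+|U_2|=h|S_3|$. So $M$ is $(\alpha^{1/3}/D)$-spread.

By Theorem~\ref{FKNP}, an independent $(\alpha^{1/3}\log^3n/D)$-random set of blocks w.h.p.\ contains a possible value of $M$. By the remark following \eqref{overflow}, such a set can w.h.p.\ be placed within $O(1)$ further choices. Hence the first $k+O(1)=O(\log\log n)$ choices w.h.p.\ contain an $(n,q,r)$-Steiner system.\qed

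\begin{thebibliography}{99}

\bibitem{DKP} M. Delcourt, T. Kelly and L. Postle, Thresholds for $(n,q,2)$-Steiner systems via refined absorption, arXiv:2402.17858.

\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{DK} P. Devlin and J. Kahn, Perfect fractional matchings in $k$-out hypergraphs, \emph{Electron. J. Combin.} 24(3) (2017), P3.60.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{Freedman} D. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem{Frieze} A. Frieze, Maximum matchings in a class of random graphs, \emph{J. Combin. Theory Ser. B} 40 (1986), 196--212.

\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023).

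\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, Query-to-communication lifting for BPP, \emph{SIAM J. Comput.} 49 (2020).

\bibitem{Gottlieb} D. Gottlieb, A certain class of incidence matrices, \emph{Proc. Amer. Math. Soc.} 17 (1966), 1233--1237.

\bibitem{JP} V. Jain and H. T. Pham, Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings, arXiv:2212.06109.

\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008), 1--28.

\bibitem{Kahn} J. Kahn, Hitting times for Shamir's problem, \emph{Trans. Amer. Math. Soc.} 375 (2022), 627--668.

\bibitem{KKKMO} D. Y. Kang, T. Kelly, D. K\"uhn, A. Methuku and D. Osthus, Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor, arXiv:2206.14472.

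\bibitem{K14} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{K22} P. Keevash, The optimal edge-colouring threshold, arXiv:2212.04397.

\bibitem{K24} P. Keevash, A short proof of the existence of designs, arXiv:2411.18291.

\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} 32 (1986), 445--446.

\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.

\bibitem{Postle} L. Postle, Refined absorption: a new proof of the existence conjecture and its applications to extremal and probabilistic design theory, arXiv:2510.19978.

\bibitem{SSS} A. Sah, M. Sawhney and M. Simkin, Threshold for Steiner triple systems, arXiv:2204.03964.

\bibitem{Simkin} M. Simkin, $(n,k,k-1)$-Steiner systems in random hypergraphs, arXiv:1711.01975.

\bibitem{Walkup} D. Walkup, Matchings in random regular bipartite digraphs, \emph{Discrete Math.} 31 (1980), 59--64.

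\end{thebibliography}

\end{document}
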